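\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ass}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{nota}[theo]{Notations}
\numberwithin{equation}{section}

\title{Nonlinear geometric optics for quasilinear waves\\ crossing a fold caustic}
\author{Claude}
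\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify weakly nonlinear geometric optics across a fold caustic for quasilinear wave equations in $d\ge2$ space dimensions, a class that includes compressible potential flow. In the formal theory of Hunter and Keller, a wave of amplitude and wavelength $\eps$ obeys a Burgers equation along each ray and undergoes a Hilbert transform at the caustic. We prove that, for small $\eps$, the exact solution exists for as long as this profile stays smooth, and that it follows the profile with a rate of convergence, uniformly up to and including the caustic. The result holds for pulses near any fold, and for wavetrains near strictly convex folds. Earlier rigorous work on caustic crossing concerned semilinear equations. In the quasilinear case the coefficients have gradients of size $\eps^{-1/6}$ throughout the crossing, so the usual energy estimates fail. We replace them by an estimate showing that waves cannot concentrate near the caustic.
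\end{abstract}

\tableofcontents

\section{Introduction}

We study high frequency solutions of quasilinear wave equations whose rays have an envelope. Our objective is to construct exact solutions that pass through this caustic, on a time interval independent of the wavelength $\eps$, and to describe them before, during and after the crossing.

For quasilinear equations, weakly nonlinear geometric optics is rigorously established as long as the phase stays smooth \cite{Gu,JMR1}. The linear theory of a fold caustic is also classical \cite{Lu,GS}. Hunter and Keller \cite{HK} combined the two formally. They predicted that nonlinear effects are of order one along the rays but negligible in the caustic layer, where the profile is replaced by its Hilbert transform.

Rigorous results beyond caustics require more special nonlinearities; see the survey \cite{Du}. Joly, M\'etivier and Rauch treated semilinear equations that are globally Lipschitz \cite{JMR2} or dissipative \cite{JMR3}, where global existence is known in advance. Focusing at a point was studied by Carles and Rauch \cite{CR} and by Carles and Lannes \cite{CL}. The recent work of Wang and Williams \cite{WW} on pulses along grazing rays also assumes a Lipschitz semilinear term. We know of no earlier justification of the theory of \cite{HK} for a quasilinear equation, and of no proof that the exact solution survives the crossing.

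Our strategy comes from the work of Coulombel and Williams \cite{CW} on pulses reflecting off a boundary. We take from it the passage to a singular system, the pairing of an $L^2$ estimate with an estimate uniform in the normal variable, and the use of moment-zero approximations with a cutoff tied to a power of $\eps$. Singular systems go back to \cite{JMR1,Wi}, and the low frequency cutoff to Alterman and Rauch \cite{AR}. In \cite{CW} the frequency must be hyperbolic, and glancing frequencies are excluded. Here the caustic plays the role of the boundary, and the frequency of the wave is glancing exactly on it.

The paper makes three contributions.

1) We construct exact quasilinear solutions that cross a fold caustic at the weakly nonlinear amplitude. No smallness, symmetry or analyticity is required.

2) We prove the law of \cite{HK} with a rate of convergence, and we identify the field inside the caustic layer.

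3) We prove an energy estimate, uniform in $\eps$, for metrics whose gradient grows like the power $-1/4$ of the distance to a convex hypersurface.

\subsection{Exact solutions and singular systems}

Write $x=(x',z)\in\R^{1+d}$, with $x'=(x_0,\dots,x_{d-1})$, $t=x_0$ and $z=x_d$. The indices $\mu,\nu$ run from $0$ to $d$, the indices $i,j$ run from $0$ to $d-1$, and repeated indices are summed. In coordinates adapted to a fold (Section \ref{sec:fold}), the caustic is $\{z=0\}$. The incident and outgoing phases are $\phi_-$ and $\phi_+$, where
\[
\phi_\pm=x_1\pm\psi(z),\qquad \psi(z)=\tfrac23z^{3/2},\qquad z\ge0 .
\]
We consider real solutions of
\begin{equation}\label{main}
\begin{split}
&g^{\mu\nu}(x,\partial\Phi)\,\partial_\mu\partial_\nu\Phi=F(x,\partial\Phi)+\eps\,m(x,\partial\Phi)\,f\Big(x,\frac{\phi_-}{\eps}\Big),\\
&\Phi=0\quad\text{in }t<0,
\end{split}
\end{equation}
where $F(x,0)=0$ and $m(x,0)=1$. The source $f(x,\theta)$ launches the incident wave away from the caustic. We take $\theta\in\LL$, with $\LL=\R$ for pulses and $\LL=\T=\R/2\pi\mathbb Z$ for wavetrains. The factor $m$ makes the class stable under division by a function of $(x,\partial\Phi)$. Perturbations of any smooth irrotational isentropic gas flow satisfy an equation of this form, with $\Phi$ the perturbation of the velocity potential.

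We look for $\Phi=\eps\Psi(x,x_1/\eps)$. Set $D_1=\partial_1+\eps^{-1}\partial_\theta$, $D_\mu=\partial_\mu$ for $\mu\ne1$, and $U=D\Psi$. Then $\partial\Phi=\eps U$, and $\Psi(x,\theta)$ should solve the \emph{singular system}
\begin{equation}\label{sing}
\begin{split}
&\cP\Psi:=(P_0+h^{\mu\nu}D_\mu D_\nu)\Psi=\cF:=\eps^{-1}F(x,\eps U)+m(x,\eps U)f_\eps,\\
&\Psi=0\quad\text{in }t<0,
\end{split}
\end{equation}
where
\[
P_0=g^{\mu\nu}(x,0)D_\mu D_\nu,\qquad h=g(x,\eps U)-g(x,0),\qquad f_\eps=f(x,\theta-\psi(z)/\eps).
\]
Linear theory suggests that $U$ and $Dh$ have the size of the weight
\[
w(z)=\big(\min(|z|,1)+\eps^{2/3}\big)^{-1/4}.
\]
The wave touches the caustic throughout an interval of time. The standard energy estimate therefore allows growth like $\exp(C\eps^{-1/6})$, which no power of $\eps$ in the accuracy of an approximate solution can offset. However, a ray spends a time at most of order $\delta^{1/2}$ within distance $\delta$ of a strictly convex hypersurface. So the integral of $w$ along any ray is bounded. Theorem \ref{lin} turns this observation into an estimate.

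\subsection{Assumptions and main results}

\begin{ass}\label{A1}
The functions $g,F,m$ are smooth, and bounded with all their derivatives, for $x\in\R^{1+d}$ and $u=\partial\Phi$ near $0$. The matrix $g$ is symmetric, $g^{dd}\equiv1$, and
\[
g^{\mu\nu}(x,0)\partial_\mu\partial_\nu=\partial_z^2-r^{ij}(x)\partial_i\partial_j .
\]
The matrix $r$ has exactly one positive eigenvalue, and $r^{00}$ and $|\det r|$ are bounded below by a positive constant.
\end{ass}

\begin{ass}[Fold]\label{A2}
For some $z_0>0$, we have $r^{11}=z$ and $r^{01}<0$ when $0\le z\le z_0$, and $r^{11}\le z/2$ when $-z_0\le z\le0$.
\end{ass}

Thus $\phi_\pm$ solve the eikonal equation. The function $e:=r^{11}-z$ vanishes for $0\le z\le z_0$, so it vanishes to infinite order at $z=0$.

\begin{ass}[Convexity]\label{A3}
There are constants $c>0$ and $c_1\in\R$ such that $\partial_zr+c_1r\ge cI$ on $\{z=0\}$.
\end{ass}

Locally, this says that all rays tangent to the caustic bend strictly toward $z>0$. We show in Section \ref{sec:fold} that Assumptions \ref{A1}--\ref{A3} can be arranged near \emph{every} fold point of the front of a pulse. For wavetrains they can be arranged near every strictly convex fold.

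\begin{ass}\label{A4}
The source $f$ is smooth, with $x$-support in a compact set $\cK\subset\{t>0,\ 0<z<z_0\}$. It is of Schwartz class if $\LL=\R$, and has mean zero in $\theta$ if $\LL=\T$. The time $T>0$ is such that the causal future of $\cK$ for the metric $g(x,0)$, intersected with $\{t\le T\}$, lies in $\{|z|<z_0\}$.
\end{ass}

\begin{nota}
(a) $Z^\alpha$ denotes a derivative in $(x',\theta)$, and $k$ is the frequency dual to $\theta$. We write $D_\theta=-i\partial_\theta$. The operator $J$ is the Fourier multiplier $e^{-i\pi\sgn(k)/4}$, so that $H=J^2$ is the Hilbert transform.

(b) For $T_1\le T$, $|V|_n$ is the norm of $H^n((-\infty,T_1)\times\R^{d-1}\times\LL)$ in the variables $(x',\theta)$, and $\|V\|_n^2=\int|V(z)|_n^2\,dz$. No constant below depends on $T_1$.

(c) We set $n_0=d+7$, $n_1=n_0+4$, and
\[
[v]=\sup_z\big(w^{-1}|Dv(z)|_{n_0}+w\,|\eps D_1\partial_zv(z)|_{n_0}\big).
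\]

(d) $F_u$ and $g_u$ are derivatives with respect to $u$ at $u=0$.
\end{nota}

The following theorem is our main result. It is a consequence of Theorem \ref{precise}, which gives a single approximation valid for all $z$.

\begin{theo}\label{thm}
Make Assumptions \ref{A1}--\ref{A4}, and suppose that the solution $a$ of the profile equations \eqref{prof} is regular up to time $T$. There exist $\eps_0,\kappa,C>0$ such that, for $0<\eps\le\eps_0$, problem \eqref{main} has a (necessarily unique) smooth solution $\Phi_\eps$ on $\{t\le T\}$ with the following properties.

(a) It is supported in $\{|z|<z_0\}$, and $|\partial\Phi_\eps|\le C\eps w$.

(b) For $\eps^{1/2}\le|z|\le z_0$,
\[
\Big|\partial\Phi_\eps-\eps\,1_{z>0}\,z^{-1/4}\sum_\pm a\Big(\pm\sqrt z,x',\frac{\phi_\pm}{\eps}\Big)d\phi_\pm\Big|\le C\eps^{1+\kappa}|z|^{-1/4}.
\]

(c) Fix $Y\in\R$ and set
\[
B(x',\theta)=2\sqrt\pi\,|D_\theta|^{1/6}\Ai(-|D_\theta|^{2/3}Y)\,Ja(0^-,x',\theta).
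\]
Then, uniformly on $\{z=\eps^{2/3}Y,\ t\le T\}$ as $\eps\to0$,
\[
\eps^{-5/6}\partial\Phi_\eps=B(x',x_1/\eps)\,dx_1+o(1),\qquad
\eps^{1/6}\partial_1^2\Phi_\eps=\partial_\theta B(x',x_1/\eps)+o(1).
\]
\end{theo}

\begin{rem}
1. The hypothesis on $a$ means that the profile has not broken before time $T$. It holds, for example, when $f$ is smaller than a constant independent of $\eps$ (Proposition \ref{profiles}).

2. Part (c) shows that the amplification of $\partial^2\Phi_\eps$ by $\eps^{-1/6}$ does occur, on a whole interval of time, when a nontrivial wave reaches the caustic.

3. We do not treat cusp caustics, profiles containing shocks, or general first order systems. The exponent $\kappa$ given by the proof is small and is not optimized.
\end{rem}

\subsection{Profile equations}

We parametrize both sheets of the wave by $s=\pm\sqrt z\in[-s_0,s_0]$, where $s_0=\sqrt{z_0}$. The incident sheet is $s<0$. The differential of the phase is $\omega(s)=dx_1+s\,dz$. With coefficients evaluated at $x=(x',s^2)$, set
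\[
\cT=\partial_s-2r^{1j}\partial_j-F_u\cdot\omega,\qquad \Gamma(s,x')=(g^{\mu\nu}_u\cdot\omega)\,\omega_\mu\omega_\nu .
\]
The characteristics of $\cT$ project onto the rays, and $t$ increases with $s$ along them. The profile $a(s,x',\theta)$ solves
\begin{equation}\label{prof}
\begin{split}
&\cT a+|s|^{-1/2}\,\Gamma\,a\,\partial_\theta a=1_{s<0}\,|s|^{1/2}f(x',s^2,\theta)\qquad(s\ne0),\\
&a(0^+)=Ha(0^-),\qquad a(-s_0)=0 .
\end{split}
\end{equation}
We call $a$ \emph{regular up to time $T$} if, on each of $[-s_0,0^-]$ and $[0^+,s_0]$, it is continuous with values in $H^n(\{t<T\})$ for every $n$. The jump condition says that
\[
b:=J^{-\sgn s}a
\]
is continuous at $s=0$.

\subsection{Error analysis}

The proof is a continuity argument on the norm $[\Psi]$. Assume that $[\Psi]\le K$. Then Theorem \ref{lin} applies, and it bounds the tangential derivatives of $U$ in a weighted $L^2$ space. We compare $\Psi$ with an Airy-type integral $\Psi^a$ built from a moment-zero approximation of $b$, together with a corrector for the interaction of the two sheets. Theorem \ref{lin} shows that $\Psi-\Psi^a$ is small in $L^2$. Interpolation and the Green function of the Airy equation then give $[\Psi-\Psi^a]\le C(K)\eps^\kappa$. Since $[\Psi^a]$ is bounded independently of $K$, the argument closes.

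\section{Exact solution of the singular problem}

\subsection{Main estimate for the linearized problem}

In this subsection there is no variable $\theta$. We write $\|\cdot\|$ for the $L^2$ norm in $x$, and $|\cdot|_0$ for the $L^2$ norm in $x'$ at fixed $z$. Let $G=g(x,0)+h$, where $h$ is a real symmetric Lipschitz matrix such that
\begin{equation}\label{hyp}
h^{dd}=0,\qquad |h|\le K\eps^{5/6},\qquad|\partial_{x'}h|\le Kw,\qquad|\partial_zh|\le K/w .
\end{equation}
Implicit constants may depend on $K$, but not on $\eps$ or $\gamma$.

\begin{theo}\label{lin}
For all $K\ge1$ and $\vartheta>0$ there exist $\gamma\ge1$ and $\eps_0>0$ with the following property. If $\eps\le\eps_0$ and \eqref{hyp} holds on $\{t\le T_1\}$, then every $v\in H^2(\{t<T_1\})$ that vanishes in $t<0$ satisfies
\[
\|e^{-\gamma t}w^{1/2}\partial v\|_{L^2(t<T_1)}\le\vartheta\,\|e^{-\gamma t}w^{-1/2}G^{\mu\nu}\partial_\mu\partial_\nu v\|_{L^2(t<T_1)} .
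\]
\end{theo}

The theorem rests on the next proposition. For a fixed metric, related estimates near a curved hypersurface were proved by Tataru \cite{Ta} and Blair \cite{Bl}. We need one that is uniform under \eqref{hyp}. We obtain it by combining a positive commutator in the style of Mourre \cite{Mo} with the multipliers $\partial_zv$ and $v$.

\begin{prop}\label{nonconc}
Suppose that \eqref{hyp} holds on $\R^{1+d}$. Let $P=\partial_\mu G^{\mu\nu}\partial_\nu$, let $W=\gamma+w$ with $\gamma\ge1$, and set
\[
\cE(v)=\|W^{-1/2}Pv\|^2+\|W^{1/2}\partial v\|^2+\|W^{1/2}v\|^2 .
\]
If $\eps\le\eps_0(K)$, $\eps^{2/3}\le\delta\le1$, and $v\in H^1$ satisfies $Pv\in L^2$, then
\begin{equation}\label{layer}
\int_{|z|\le\delta}|\partial v|^2\,dx\le C(K)\,\delta^{2/7}\,\cE(v).
\end{equation}
\end{prop}

\begin{proof}
\textbf{1. Localization.} Adding a term $O(w|\partial v|+w|v|)$ to $Pv$ changes $\cE$ by at most a constant factor. So we may cut off in $z$ and assume that $v$ is supported in $|z|\le\delta_1$, where $\delta_1=\delta_1(K)$ is small and is fixed in step 3. The estimate is trivial when $\delta\gtrsim\delta_1$.

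Replace $z$ by $z-c_1z^2/4$ and divide the operator by $(1-c_1z/2)^2$. This preserves $G^{dd}=1$ and, up to constants, \eqref{hyp}. It replaces $\partial_zr|_{z=0}$ by $\partial_zr+c_1r$. We may therefore assume that $r_1(x'):=\partial_zr(x',0)\ge cI$. On $|z|\le\delta_1$ we can then write
\begin{equation}\label{expand}
G=G_0(x')-z\,\mathrm{diag}(r_1(x'),0)+E,\qquad|\partial_zE|\le C(K)(\delta_1+\eps^{2/3})^{1/4},
\end{equation}
with $C(K)$ independent of $\delta_1$. We extend $E$ to be constant in $z$ on each side of this strip.

\textbf{2. Dyadic decomposition.} Let $(S_\lambda)$, $\lambda=1,2,4,\dots$, be a Littlewood--Paley decomposition in $x'$ with real even symbols. Since $G^{dd}=1$ and $G^{dj}=h^{dj}$,
\[
[P,S_\lambda]v=\partial_j[G^{j\nu},S_\lambda]\partial_\nu v+[h^{dj},S_\lambda]\partial_j\partial_zv+[\partial_zh^{dj},S_\lambda]\partial_jv .
\]
At fixed $z$, estimate \eqref{CM} and the boundedness of $\partial_zh$ give
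\[
\sum_\lambda|[P,S_\lambda]v|_0^2\lesssim w^2|\partial v|_0^2 .
\]
Hence $\sum_\lambda\cE(S_\lambda v)\lesssim\cE(v)$, and it suffices to prove \eqref{layer} for one block. From now on $v$ is real, has tangential frequency $\lambda$, and $\cE=\cE(v)$. The equation shows that $v\in H^2$. Note also that $\lambda^2\|W^{1/2}v\|^2\lesssim\cE$.

\textbf{3. A positive commutator.} We claim that
\begin{equation}\label{mourre}
\lambda^{14/5}\,\|\langle\partial_z\rangle^{-2/5}v\|^2\lesssim\cE .
\end{equation}
This is clear for $\lambda=1$, so let $\lambda\ge2$. Let $A$ be the Fourier multiplier in $z$ with symbol $i\alpha(\xi)$, where $\alpha(\xi)=\xi\langle\xi\rangle^{-4/5}$. It is real and skew-adjoint. The commutator $[A,z]$ has symbol $\alpha'(\xi)\ge\frac15\langle\xi\rangle^{-4/5}$. By \eqref{expand} and Lemma \ref{comm},
\[
-2(Pv,Av)=([G,A]\partial v,\partial v)\ge\frac c5\|\langle\partial_z\rangle^{-2/5}\partial_{x'}v\|^2-C\|\partial_zE\|_\infty\|\langle\partial_z\rangle^{-2/5}\partial v\|^2 .
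\]
Fix $\delta_1$ and $\eps_0$ so that $C\|\partial_zE\|_\infty\le c/10$, and multiply by $\lambda^{4/5}$. The remaining error satisfies
\[
\lambda^{4/5}\|\langle\partial_z\rangle^{-2/5}\partial_zv\|^2\lesssim\lambda^2\|v\|^2+\|\partial_zv\|^2\lesssim\cE .
\]
The symbols $\lambda^{4/5}\alpha(\xi)/(\lambda+i\xi)$ satisfy the Mikhlin conditions uniformly in $\lambda$. The weighted multiplier theorem of Appendix \ref{app} therefore gives
\[
\lambda^{4/5}\|W^{1/2}Av\|\lesssim\|W^{1/2}(\lambda+\partial_z)v\|\lesssim\cE^{1/2}.
\]
So $\lambda^{4/5}|(Pv,Av)|\lesssim\cE$, and \eqref{mourre} follows.

\textbf{4. The flux through the levels of $z$.} Define three functions of $z$:
\[
Q=\int G^{\mu\nu}\partial_\mu v\,\partial_\nu v\,dx',\qquad
X=2\int G^{d\nu}\partial_\nu v\,\partial_zv\,dx'-Q,\qquad
I=\int v\,G^{d\nu}\partial_\nu v\,dx' .
\]
Multiplying $Pv$ by $\partial_zv$ and by $v$ gives
\[
X'=2\int Pv\,\partial_zv\,dx'-\int\partial_zG^{\mu\nu}\partial_\mu v\,\partial_\nu v\,dx',\qquad Q=I'-\int v\,Pv\,dx' .
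\]
The first identity shows that $\sup|X|\lesssim\cE$. The second shows that
\[
2|\partial_zv|_0^2=X+I'-\int v\,Pv\,dx'-2\int h^{dj}\partial_jv\,\partial_zv\,dx' .
\]
Integrate this against the square of a cutoff adapted to an interval of length $\ell$, and integrate the term $I'$ by parts. We have
\[
|I|\lesssim|v|_0\big(|\partial_zv|_0+\|h\|_\infty|\partial_{x'}v|_0\big),\qquad
\int|v\,Pv|\,dx\lesssim\lambda^{-1}\cE,\qquad\|h\|_\infty^2\lesssim\eps^{5/3}.
\]
Set $\Sigma=\sup_z|v|_0^2$, which is finite. Young's inequality yields, for $\ell\ge\max(\lambda^{-1},\eps^{2/3})$,
\begin{equation}\label{flux}
M(\ell):=\sup_{z_1}\int_{|z-z_1|\le\ell}|\partial_zv|_0^2\,dz\lesssim\ell\,\cE+\Sigma/\ell .
\end{equation}

\textbf{5. Splitting in the normal frequency.} For $\varrho\ge1$, write $v=v^<+v^>$ using a smooth cutoff to $|\xi|\lesssim\varrho$. By \eqref{mourre} and Bernstein's inequality,
\begin{equation}\label{low}
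\|v^<\|^2\lesssim\varrho^{4/5}\lambda^{-14/5}\cE,\qquad\sup_z|v^<|_0^2\lesssim\varrho^{9/5}\lambda^{-14/5}\cE .
\end{equation}
The function $v^>$ is the convolution of $\partial_zv$ with $q(\varrho z)$, where $q$ is a fixed bounded and rapidly decreasing function. Hence
\begin{equation}\label{high}
\int_{|z|\le\delta}|v^>|_0^2\,dz\lesssim\varrho^{-2}M(\delta),\qquad\sup_z|v^>|_0^2\lesssim\varrho^{-1}M(1/\varrho).
\end{equation}

Let $\ell_0=\max(\delta,\lambda^{-14/19})$. Take $\varrho=1/\ell_0$, so that $\varrho^{9/5}\lambda^{-14/5}\le\ell_0^2$. For $L\ge1$ we use $M(\ell_0)\le M(L\ell_0)$ and \eqref{flux}--\eqref{high} to get
\[
\Sigma\lesssim L\,\ell_0^2\,\cE+\Sigma/L .
\]
Choosing $L$ large gives
\begin{equation}\label{sigma}
\Sigma\lesssim\ell_0^2\,\cE,\qquad M(\ell_0)\lesssim\ell_0\,\cE .
\end{equation}

\textbf{6. Conclusion.} Suppose first that $\ell_0=\delta$. Then $M(\delta)\lesssim\delta\cE$, which settles the normal derivative. Taking $\varrho=\lambda\delta^{5/14}\ge1$ in \eqref{low} and \eqref{high}, we obtain
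\[
\lambda^2\int_{|z|\le\delta}|v|_0^2\,dz\lesssim\big((\varrho/\lambda)^{4/5}+\delta(\lambda/\varrho)^2\big)\cE=2\delta^{2/7}\cE .
\]

Suppose next that $\ell_0=\lambda^{-14/19}>\delta$. Then $\lambda\ell_0=\ell_0^{-5/14}\le\delta^{-5/14}$. By \eqref{sigma}, the same integral is at most $2\delta\lambda^2\Sigma\lesssim\delta^{2/7}\cE$. For the normal derivative, the equation gives $|\partial_z^2v|_0\lesssim|Pv|_0+(\lambda+w)|\partial v|_0$. Hence
\[
\sup_z|\partial_zv|_0^2\le2\int|\partial_zv|_0\,|\partial_z^2v|_0\,dz\lesssim\lambda\cE .
\]
Together with \eqref{sigma}, this gives $M(\delta)\lesssim\min(\lambda^{-1/2},\delta\lambda)\,\cE\le\delta^{1/3}\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
\textbf{1.} Since $Pv-G^{\mu\nu}\partial_\mu\partial_\nu v=O(w|\partial v|)$ and $\vartheta$ is arbitrary, it suffices to prove the estimate for $P$. For $t>T_1$, extend $h$ by its value at $T_1$ times a cutoff that vanishes for $t\ge T_1+1$. This preserves \eqref{hyp} up to a constant. Extend $v$ as the finite energy solution of $Pv=0$ in $t>T_1$. Because $h=0$ for large $t$, we have $e^{-\gamma t}v\in H^1$ for all $\gamma\ge\gamma_0$, with $\gamma_0$ independent of $\eps$. Set
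\[
N_0=\gamma\|e^{-\gamma t}\partial v\|^2,\qquad N_1=\|e^{-\gamma t}w^{1/2}\partial v\|^2,\qquad R=\|e^{-\gamma t}w^{-1/2}Pv\|^2 .
\]
The usual energy identity, with the timelike multiplier $r^{0j}\partial_jv$, has error terms $O(w|\partial v|^2)$. It gives
\begin{equation}\label{energy}
N_0\lesssim N_1+R .
\end{equation}

\textbf{2.} Let $v_\gamma=e^{-\gamma t}v$. At each fixed $z$ we have $\gamma|v_\gamma|_0\le|e^{-\gamma t}\partial_tv|_0$. Moreover,
\[
Pv_\gamma=e^{-\gamma t}\big(Pv+O(\gamma|\partial v|+\gamma^2|v|+\gamma w|v|)\big).
\]
Therefore $\cE(v_\gamma)\lesssim N_0+N_1+R$. Let $\eps^{2/3}\le\delta\le1$. Summing \eqref{layer} over dyadic layers, and using $\frac27-\frac14=\frac1{28}$, we get
\[
\int_{|z|\le\delta}w|\partial v_\gamma|^2\,dx\lesssim\delta^{1/28}(N_0+N_1+R).
\]
We also have $\gamma^2\sup_z|v_\gamma|_0^2\le2\gamma^2\|v_\gamma\|\,\|\partial_zv_\gamma\|\lesssim N_0$. The contribution of $\gamma v_\gamma$ to the same weighted integral is thus $O(\delta^{3/4}N_0)$. Adding the region $|z|\ge\delta$ and using \eqref{energy}, we find
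\[
N_1\lesssim\big(\delta^{1/28}+\delta^{-1/4}\gamma^{-1}\big)(N_1+R).
\]
It remains to choose $\delta$ small, then $\gamma$ large, and $\eps_0\le\delta^{3/2}$.
\end{proof}

\begin{rem}\label{slices}
Restriction to the hypersurface $\theta=\theta_0+x_1/\eps$ turns $D$ into $\partial$. Integrating in $\theta_0\in\LL$ shows that Theorem \ref{lin} also holds for functions of $(x,\theta)$, with $\partial$ replaced by $D$ both in the estimate and in \eqref{hyp}.
\end{rem}

\subsection{Estimates uniform in the normal variable}

Here $v(x,\theta)$ belongs to $H^\infty(\{t<T_1\})$ and is supported in $\{|z|<z_0\}$. Let $\sum'$ denote a sum over $(i,j)\ne(1,1)$, so that
\begin{equation}\label{P0}
P_0v=\partial_z^2v-(z+e)D_1^2v-{\textstyle\sum'}r^{ij}D_iD_jv .
\end{equation}
Each term of $\sum'$ is an ordinary tangential derivative of a component of $Dv$. We set $z_-=\max(-z,0)$. For $|z|\le z_0$ and all $\alpha$, we have $|Z^\alpha e|\lesssim z_-^4$. The term involving $e$ is controlled by ellipticity in the shadow region.

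\begin{lem}\label{shadow}
For every $n$,
\[
\sum_{|\alpha|\le n}\|z_-^2D_1^2Z^\alpha v\|_0\lesssim\sum_{|\alpha|\le n+1}\|Z^\alpha Dv\|_0+\sum_{|\alpha|\le n}\|w^{-1/2}Z^\alpha P_0v\|_0 .
\]
The same estimate holds, with the same constant, if $e^{-\gamma t}$ is inserted in every norm.
\end{lem}

\begin{proof}
In $z<0$ we have
\[
\partial_z^2v+|r^{11}|D_1^2v=q:=P_0v+{\textstyle\sum'}r^{ij}D_iD_jv,\qquad|r^{11}|\ge z_-/2 .
\]
Multiply by $z_-^3D_1^2v$ and integrate in $(x_1,\theta,z)$ only. Integration by parts gives
\[
\int z_-^3|\partial_zD_1v|^2+\frac12\int z_-^4|D_1^2v|^2\le\int|z_-q|\,|z_-^2D_1^2v|+3\int z_-|D_1v|^2 .
\]
Since $z_-\lesssim w^{-1/2}$, this proves the case $n=0$. For the general case, apply it to $Z^\alpha v$ and use induction. The commutator $[Z^\alpha,e]D_1^2v$ is bounded by $z_-^2\sum_{|\beta|<|\alpha|}|D_1^2Z^\beta v|$. We have not integrated by parts in $t$, so any weight depending on $t$ may be inserted.
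\end{proof}

\begin{prop}\label{supest}
We have $[v]\lesssim\|Dv\|_{n_0+3}+\|w^{-1/2}P_0v\|_{n_0+2}$.
\end{prop}

\begin{proof}
\textbf{1.} Let $q=\partial_z^2v-zD_1^2v$. The integral $\int_{|z|\le z_0}w^3\,dz$ is bounded uniformly in $\eps$. By the Cauchy--Schwarz inequality, \eqref{P0} and Lemma \ref{shadow},
\[
\int w\,|q|_{n_0+2}\,dz\lesssim\|w^{-1/2}q\|_{n_0+2}\lesssim\|Dv\|_{n_0+3}+\|w^{-1/2}P_0v\|_{n_0+2}.
\]

\textbf{2.} Take the Fourier transform in $(x_1,\theta)$, with dual variables $(\xi_1,k)$, and let $\eta=\xi_1+k/\eps$. Then $\hat v''+\eta^2z\hat v=\hat q$. Since $\hat v$ has compact support in $z$, for $\eta\ne0$ it equals $\int\mathsf K(z,z')\hat q(z')\,dz'$, where
\[
\mathsf K=-\pi|\eta|^{-2/3}\Ai\big(-|\eta|^{2/3}\min(z,z')\big)\Bi\big(-|\eta|^{2/3}\max(z,z')\big).
\]
Let $\varpi(z)=(|z|+\langle\eta\rangle^{-2/3})^{-1/4}$. For $|z|,|z'|\le z_0$, the standard asymptotics of the Airy functions give
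\[
|\eta\mathsf K|\lesssim\varpi(z)\varpi(z'),\qquad|\partial_z\mathsf K|\lesssim\varpi(z')/\varpi(z).
\]
(In the shadow region, the decay of $\Ai$ compensates the growth of $\Bi$.) Moreover,
\[
1\lesssim\varpi\lesssim\langle\eps\eta\rangle^{1/6}w,\qquad\eps|\eta|/\varpi\lesssim\langle\eps\eta\rangle/w,\qquad\langle\eps\eta\rangle\lesssim\langle(\xi_1,k)\rangle .
\]
It follows that
\[
w^{-1}\big(|\eta\hat v|+|\hat v'|\big)+w\,|\eps\eta\,\hat v'|\lesssim\langle(\xi_1,k)\rangle^2\int w\,|\hat q|\,dz' .
\]
The same holds for $Z^\alpha v$. Minkowski's inequality and step 1 now bound the terms of $[v]$ that involve $D_1v$ and $\partial_zv$. For $j\ne1$ we use $|\partial_jv(z)|_{n_0}\le\int|\partial_zv|_{n_0+1}\,dz$.
\end{proof}

\subsection{A priori estimates for the exact solution}

For fixed $\eps$, problem \eqref{sing} reduces in the usual way to a symmetric hyperbolic system for $U$ in the variables $(x,\theta)$. It therefore has a local $H^\infty$ solution. This solution can be continued as long as $\eps U$ stays small and $U$ stays bounded in $W^{1,\infty}$; see \cite[Chapter 2]{Ma}.

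\begin{prop}\label{apriori}
Let $K\ge1$ and $\eps\le\eps_0(K)$. Suppose that $\Psi$ is an $H^\infty$ solution of \eqref{sing} on $\{t\le T_1\}$, where $T_1\le T$, and that $[\Psi]\le K$. Then $\Psi$ is supported in $\{|z|<z_0\}$, and $h$ satisfies the hypothesis of Remark \ref{slices} with a constant $C(K)$. Moreover,
\begin{equation}\label{highnorm}
\|w^{1/2}U\|_{n_1}+\|w^{-1/2}P_0\Psi\|_{n_1-1}\le C(K).
\end{equation}
\end{prop}

\begin{proof}
\textbf{1. The coefficients.} By Sobolev embedding in $(x',\theta)$ and the choice of $n_0$,
\begin{equation}\label{pointwise}
|Z^\alpha U|\lesssim w\quad\text{for }|\alpha|\le(n_1+1)/2,\qquad|\eps\partial_zU_1|\lesssim1/w .
\end{equation}
The operators $\eps D_j$ are combinations of $\partial_{x'}$ and $\partial_\theta$ with bounded constant coefficients. Hence $|h|\lesssim\eps w\le\eps^{5/6}$ and $|D_jh|\lesssim w$. The statement on the support follows from finite propagation speed and Assumption \ref{A4}.

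For $j\ne1$ we have $|\eps\partial_zU_j|=|\eps\partial_jU_d|\lesssim\eps w$. Since $h^{dd}=0$, equations \eqref{sing} and \eqref{P0} give $|\eps\partial_zU_d|\lesssim|z|w+\eps w^2$. Now $|z|w^2\lesssim1$ on the support, and $\eps w^3\le1$. Therefore
\begin{equation}\label{dz}
|\eps\partial_zU|\lesssim1/w,
\end{equation}
and so $|\partial_zh|\lesssim1/w$.

\textbf{2. Commutators.} Let $U_{\le n}=\sum_{|\alpha|\le n}|Z^\alpha U|$, and define $f_{\le n}$ from $f_\eps$ in the same way. For $|\alpha|\le n_1$, the chain rule and \eqref{pointwise} give
\[
|Z^\alpha(h/\eps)|\lesssim U_{\le|\alpha|},\qquad|Z^\alpha\cF|\lesssim U_{\le|\alpha|}+f_{\le|\alpha|}.
\]
Indeed, in each product at most one factor has order greater than $n_1/2$, and every other factor carries a power of $\eps$.

Since $h^{dd}=0$, the expression $h^{\mu\nu}D_\mu D_\nu\Psi$ is a sum of terms $(h^{j\nu}/\eps)\,\eps D_jU_\nu$. Apply Leibniz's rule and bound the factor of lower order by \eqref{pointwise}. This gives
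\begin{align}
|[Z^\alpha,h^{\mu\nu}D_\mu D_\nu]\Psi|&\lesssim w\,U_{\le n_1}&&(|\alpha|\le n_1),\notag\\
|Z^\alpha P_0\Psi|&\lesssim w\,U_{\le n_1}+f_{\le n_1}&&(|\alpha|\le n_1-1).\label{P0Psi}
\end{align}
The term $zD_1^2$ in \eqref{P0} commutes with $Z^\alpha$. Hence, for $|\alpha|\le n_1$,
\[
|[Z^\alpha,P_0]\Psi|\lesssim U_{\le n_1}+z_-^4\sum_{|\beta|<n_1}|D_1^2Z^\beta\Psi| .
\]
The last sum is controlled by Lemma \ref{shadow} and \eqref{P0Psi}.

\textbf{3.} Altogether, with $C(K)$ independent of $\gamma$,
\[
\sum_{|\alpha|\le n_1}\|e^{-\gamma t}w^{-1/2}\cP Z^\alpha\Psi\|_0\le C(K)\big(\|e^{-\gamma t}w^{1/2}U_{\le n_1}\|_0+\|f_\eps\|_{n_1}\big).
\]
The norm $\|f_\eps\|_{n_1}$ does not depend on $\eps$. Apply Theorem \ref{lin} to each $Z^\alpha\Psi$, with $\vartheta$ so small that the first term on the right is absorbed. This bounds $\|w^{1/2}U\|_{n_1}$, and \eqref{P0Psi} completes the proof.
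\end{proof}

\section{Construction of the leading profiles}

In this section and the next, the profiles are considered on $\{t\le T\}$. Since $t$ increases along the characteristics of $\cT$, the standard transport estimate reads
\begin{equation}\label{transport}
\sup_s|c(s)|_n\lesssim\int|\cT c|_n\,ds\qquad\text{if }c(-s_0)=0 .
\end{equation}

\begin{prop}\label{profiles}
If $f$ is small in a Sobolev norm of sufficiently high order, then \eqref{prof} has a solution that is regular up to time $T$.

Any regular solution is supported in $\{t>0,\ |s|\le s_1\}$ for some $s_1<s_0$, and has mean zero if $\LL=\T$. The function $b$ is absolutely continuous in $s$. Moreover $\mathsf G:=\cT b$ satisfies, for all $n$ and $l$,
\begin{equation}\label{G}
\begin{split}
&\mathsf G=J^{-\sgn s}\big(1_{s<0}|s|^{1/2}f-\tfrac12|s|^{-1/2}\,\Gamma\,\partial_\theta(a^2)\big),\\
&|\partial_s^l\mathsf G|_n\lesssim|s|^{-1/2-l}.
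\end{split}
\end{equation}
\end{prop}

\begin{proof}
On each half interval, use $|s|^{1/2}$ as the evolution variable. Then \eqref{prof} becomes a scalar equation of Burgers type with smooth coefficients, and $H$ is bounded on every $H^n$. The usual energy method therefore solves the two equations in succession for small $f$. The equation also shows that a regular solution is a smooth function of $|s|^{1/2}$ on each side. This gives \eqref{G}, because $J$ commutes with $\cT$ and $b$ has no jump.

The profile is supported on the rays issued from $\cK$, so Assumption \ref{A4} gives the statement on the support. When $\LL=\T$, the mean of $a$ solves a homogeneous linear equation, and so it vanishes.
\end{proof}

To a function $c(s,x',\theta)$ supported in $|s|\le s_1$ we associate two functions of $(x,\theta)$, defined for $|z|\le z_0$. The first is the classical oscillatory integral for a fold \cite{Lu,GS}. The second is its geometric optics form. With hats denoting Fourier transforms in $\theta$, they are
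\begin{align*}
\widehat{\cA c}\,(x,k)&=\Big(\frac{|k|}{\pi\eps}\Big)^{1/2}\int e^{ik(zs-s^3/3)/\eps}\,\hat c(s,x',k)\,ds,\\
\cS c\,(x,\theta)&=1_{z>0}\,z^{-1/4}\sum_\pm(J^{\pm1}c)\big(\pm\sqrt z,x',\theta\pm\psi(z)/\eps\big).
\end{align*}
Both preserve real functions and commute with $Z^\alpha$. Differentiating under the integral, and integrating by parts in $s$, we find
\begin{equation}\label{Aid}
\eps\partial_z\cA c=\cA(s\,\partial_\theta c),\qquad\cA(s^2\partial_\theta c)-z\cA(\partial_\theta c)=\eps\cA(\partial_sc).
\end{equation}
The change of variable $z=s^2$ gives
\begin{equation}\label{Sbound}
\|w^{\pm1/2}\cS c\|_n^2\lesssim\int|s|^{\mp1/2}|c(s)|_n^2\,ds,
\end{equation}
where for the lower sign we assume that $c=0$ on $|s|\le\eps^{1/3}$.

\begin{lem}\label{stat}
(a) If $c$ is absolutely continuous in $s$, then
\[
|\cA c(z)|_n\lesssim w(z)\int|\partial_sc|_{n+1}\,ds .
\]

(b) Suppose that $c$ is smooth in $s$ and that $\hat c=0$ for $|k|\le p$. There is an absolute constant $l_0$ such that
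\[
|(\cA c-\cS c)(z)|_n\lesssim|z|^{-1/4}\min\Big(1,\frac{\eps}{p|z|^{3/2}}\Big)\max_{l\le l_0}\sup_s|\partial_s^lc|_n .
\]
For $z<0$ the minimum may be replaced by its square.
\end{lem}

\begin{proof}
\textbf{1.} Let $\eta=k/\eps$. We use van der Corput's lemma \cite[Chapter VIII]{St}. If $|z|\le|\eta|^{-2/3}$, apply it with the third derivative of the phase. Otherwise apply it with the first derivative on $|s|\le|z|^{1/2}/2$ and with the second derivative elsewhere. For every interval $I$ we obtain
\begin{equation}\label{vdc}
|\eta|^{1/2}\Big|\int_Ie^{i\eta(zs-s^3/3)}\,ds\Big|\lesssim\big(|z|+|\eta|^{-2/3}\big)^{-1/4}\lesssim\langle k\rangle^{1/6}w(z).
\end{equation}
An integration by parts in $s$ gives (a). It also gives (b) at the frequencies where $|\eta||z|^{3/2}\le1$.

\textbf{2.} At the other frequencies, set $s=|z|^{1/2}\sigma$. The phase becomes $\eta|z|^{3/2}(\sigma\sgn z-\sigma^3/3)$. The amplitude is a symbol of order zero in $\sigma$, uniformly in $z$. For $z>0$ there are two nondegenerate critical points, $\sigma=\pm1$. Stationary phase gives the leading term $\cS c$, with a remainder smaller by the factor $(|\eta|z^{3/2})^{-1}$. For $z<0$ there is no critical point, and each integration by parts gains the same factor. We conclude by Sobolev embedding in $s$ and Plancherel's theorem.
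\end{proof}

\section{Error analysis}

\subsection{Moment-zero approximations}

The potential $\Psi$ is a primitive in $\theta$ of the profile, so low frequencies in $\theta$ must be removed, as in \cite{AR,CW}. We use the same cutoff to switch off the singular coefficient $|s|^{-1/2}$ near the caustic.

Let $\chi$ be smooth and even, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For small $p\ge\eps^{1/3}$, define $b_p$ by
\[
\cT b_p=\mathsf G_p:=\chi(s/p)\,\chi(D_\theta/p)\,\mathsf G,\qquad b_p(-s_0)=0 .
\]
Then $b_p$ is smooth in $s$, is supported in $\{t>0,\ |s|\le s_1\}$, and satisfies $\hat b_p=0$ for $|k|\le p$.

\begin{lem}\label{mz}
For all $n$ and $l$, we have $\sup_s|\partial_s^lb_p|_n\lesssim p^{-l}$ and
\begin{align}
|(1-\chi(D_\theta/p))\mathsf G|_n&\lesssim p^{1/2}|s|^{-1/2},\label{lowG}\\
\sup_s|b-b_p|_n+\int|\partial_s(b-b_p)|_n\,ds&\lesssim p^{1/2}.\label{bbp}
\end{align}
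\end{lem}

\begin{proof}
If $\LL=\T$, the left side of \eqref{lowG} is zero. If $\LL=\R$, the transform $\hat f$ is bounded in $k$ with values in $H^n(x')$, and the cutoff has support of length $O(p)$. The nonlinear term in \eqref{G} is a derivative in $\theta$, so it gains a factor $p$. This proves \eqref{lowG}. It follows that $\int|\mathsf G-\mathsf G_p|_n\,ds\lesssim p^{1/2}$. The other bounds follow from \eqref{transport}, \eqref{G} and the equations.
\end{proof}

All the negative powers of $p$ below come from a bounded number of applications of $\partial_s$, $\partial_\theta^{-1}$ and $z^{-1}$. They are therefore bounded by $p^{-N}$ for an absolute constant $N\ge1$. We choose
\[
p=\eps^{1/(24N)},\qquad\rho:=p^{1/4}+\eps^{1/12}p^{-N}\le2\eps^{1/(96N)} .
\]
We write $O_\pm$ for any function $V$ such that $\|w^{\pm1/2}V\|_n\lesssim\rho$ for every $n$. Every $O_+$ is an $O_-$. Integrating the bound of Lemma \ref{stat}(b) in $z$ shows that
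\begin{equation}\label{AS}
\cA c=\cS c+O_+
\end{equation}
whenever $c$ is one of the functions obtained below from $b_p$ by differentiation, by $\partial_\theta^{-1}$, and by multiplication by powers of $s$.

\subsection{The interaction of the two sheets}

Set $\omega^\pm=\omega(\pm\sqrt z)$ and $\zeta=1_{z>0}\,\chi(\sqrt z/p)$, and define
\begin{gather*}
A_\pm=z^{-1/4}a\big(\pm\sqrt z,x',\theta\pm\psi/\eps\big),\\
U^0=\cS(b\,\omega)=\sum_\pm A_\pm\omega^\pm,\qquad V_{\mu\nu}=\cS(\omega_\mu\omega_\nu\partial_\theta b).
\end{gather*}
The leading quadratic term of \eqref{sing} is
\begin{equation}\label{quad}
(g_u^{\mu\nu}\cdot U^0)V_{\mu\nu}=\sum_\pm\Gamma(\pm\sqrt z,x')\,A_\pm\partial_\theta A_\pm+\sum_\pm\Gamma_\pm A_\pm\partial_\theta A_\mp,
\end{equation}
where $\Gamma_\pm=(g_u^{\mu\nu}\cdot\omega^\pm)\,\omega^\mp_\mu\omega^\mp_\nu$. The first sum is accounted for by the profile equation. The second sum is a transversal interaction, and we remove it by a corrector.

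Define $A^p_\pm$ like $A_\pm$, with $a$ replaced by $J^{\sgn s}b_p$. Let $\chi_0\in C_c^\infty(-z_0,z_0)$ equal $1$ near $[-s_1^2,s_1^2]$. Our approximate solution is $\Psi^a=\Psi^0+\Psi^c$, where
\[
\Psi^0=\eps\,\chi_0(z)\,\cA(\partial_\theta^{-1}b_p),\qquad
\Psi^c=\frac{\eps^2\zeta}{4z}\sum_\pm\Gamma_\pm\,(\partial_\theta^{-1}A^p_\pm)\,A^p_\mp .
\]
It is smooth and supported in $\{t>0,\ |z|<z_0\}$.

\begin{prop}\label{approx}
We have
\begin{align}
D\Psi^a&=U^0+O_+,\label{ap1}\\
\eps D_\mu D_\nu\Psi^a&=\zeta V_{\mu\nu}+O_+,\label{ap2}\\
P_0\Psi^a&=F_u\cdot D\Psi^a+f_\eps-\zeta\,(g_u^{\mu\nu}\cdot U^0)V_{\mu\nu}+O_- .\label{ap3}
\end{align}
Moreover, for every $n$ and $|z|\le z_0$,
\begin{gather}
\|w^{1/2}D\Psi^a\|_n+\|w^{-1/2}P_0\Psi^a\|_n\lesssim1,\label{ap4}\\
|(D\Psi^a-\cA(b\,\omega))(z)|_n\lesssim\rho\,w(z).\label{ap5}
\end{gather}
\end{prop}

\begin{proof}
\textbf{1. First and second derivatives.} Where $\chi_0\ne1$, all the functions $\cS c$ vanish. By Lemma \ref{stat}(b), the errors caused by $\chi_0$ are $O(\eps p^{-N})$ in each norm $|\cdot|_n$, so we omit this cutoff. The functions $D\Psi^c$ and $\eps D^2\Psi^c$ are also $O(\eps p^{-N})$. By \eqref{Aid} and Lemma \ref{stat}(a),
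\[
D\Psi^0=\cA(b_p\,\omega),\qquad\eps D_\mu D_\nu\Psi^0=\cA(\omega_\mu\omega_\nu\partial_\theta b_p),
\]
up to terms whose norms $|\cdot|_n$ are $O(\eps p^{-N}w)$. Now \eqref{ap5} follows from \eqref{bbp} and Lemma \ref{stat}(a). The identities \eqref{ap1} and \eqref{ap2} follow from \eqref{AS}, \eqref{Sbound} and \eqref{bbp}. Inserting the factor $\zeta$ costs $\big(\int_{|s|\le2p}|s|^{-1/2}ds\big)^{1/2}\lesssim p^{1/4}$.

\textbf{2. The transport equation.} By \eqref{P0} and \eqref{Aid},
\[
P_0\Psi^0=\cA(\partial_sb_p)-2r^{1j}\cA(\partial_jb_p)-\eps\,r^{ij}\cA(\partial_i\partial_j\partial_\theta^{-1}b_p)-\eps^{-1}e\,\cA(\partial_\theta b_p).
\]
The last term is supported in $z\le0$. It is $O(\eps p^{-N})$ by $|Z^\alpha e|\lesssim z_-^4$ and the last assertion of Lemma \ref{stat}. The term before it is $O_+$.

Multiplying $\cS c$ by a function $q(x',z)$ amounts to multiplying $c$ by $q(x',s^2)$. So \eqref{AS} gives
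\[
P_0\Psi^0-F_u\cdot D\Psi^a=\cS(\cT b_p)+O_+=\cS\mathsf G_p+O_+ .
\]
By \eqref{lowG} and \eqref{Sbound}, we have $\cS\mathsf G_p=\cS(\chi(s/p)\mathsf G)+O_-$. For small $p$ we have $\zeta=1$ on $\cK$, and \eqref{G} gives
\[
\cS(\chi(s/p)\mathsf G)=f_\eps-\zeta\sum_\pm\Gamma(\pm\sqrt z,x')\,A_\pm\partial_\theta A_\pm .
\]

\textbf{3. The corrector.} On a function of $(x,\theta\pm\psi/\eps)$, the leading part of $D$ is $\eps^{-1}\omega^\pm\partial_\theta$. The covectors $\omega^\pm$ are null for $g(x,0)$, and $g^{\mu\nu}(x,0)\,\omega^+_\mu\omega^-_\nu=-2z$. Therefore
\[
P_0\Psi^c=-\zeta\sum_\pm\Gamma_\pm A^p_\pm\partial_\theta A^p_\mp+O(\eps p^{-N}).
\]
By \eqref{bbp}, replacing $A^p_\pm$ by $A_\pm$ produces an error whose norm $|\cdot|_n$ is $O(p^{1/2}z^{-1/2})$. On the support of $\zeta$ we have $w^{-1}\lesssim z^{1/4}$, and $z^{-3/4}$ is integrable. So this error is $O_-$. In view of \eqref{quad}, we have proved \eqref{ap3}.

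The same computation bounds $\|w^{-1/2}\zeta\,(g_u^{\mu\nu}\cdot U^0)V_{\mu\nu}\|_n$. Together with \eqref{ap1}, \eqref{ap3} and \eqref{Sbound}, this gives \eqref{ap4}.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

\begin{theo}\label{precise}
Under the hypotheses of Theorem \ref{thm}, there exist $\eps_0,\kappa,C>0$ such that, for $\eps\le\eps_0$, problem \eqref{sing} has an $H^\infty$ solution on $\{t\le T\}$. This solution is supported in $\{|z|<z_0\}$ and satisfies $[\Psi]\le C$. Moreover, with $T_1=T$,
\begin{equation}\label{uniform}
|(U-\cA(b\,\omega))(z)|_{n_0}\le C\eps^\kappa w(z)\qquad\text{for }|z|\le z_0 .
\end{equation}
\end{theo}

\begin{proof}
\textbf{1. The bootstrap hypothesis.} By \eqref{ap4} and Proposition \ref{supest}, we have $[\Psi^a]\le K_0$ on $\{t\le T\}$, with $K_0$ independent of $\eps$. Set $K=K_0+2$. Suppose that the solution exists up to a time $T_1\le T$ and satisfies $[\Psi]\le K$. Then Proposition \ref{apriori} applies. Let $v=\Psi-\Psi^a$. By \eqref{highnorm} and \eqref{ap4},
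\begin{equation}\label{vhigh}
\|w^{1/2}Dv\|_{n_1}+\|w^{-1/2}P_0v\|_{n_1-1}\lesssim1 .
\end{equation}

\textbf{2. The $L^2$ error estimate.} Since $|\eps U|\lesssim\eps^{5/6}$, Taylor's formula gives
\[
\cF=F_u\cdot U+f_\eps+O(\eps^{5/6}|U|),\qquad h/\eps=g_u\cdot U+O(\eps^{5/6}|U|).
\]
We also have $|h/\eps|\lesssim w$. Because $p^2\ge\eps^{2/3}$, we have $|\zeta V_{\mu\nu}|\lesssim w$ as well. Insert \eqref{ap2} and \eqref{ap3} in the identity
\[
\cP v=\cF-P_0\Psi^a-(h^{\mu\nu}/\eps)\,\eps D_\mu D_\nu\Psi^a .
\]
This yields
\[
\cP v=F_u\cdot Dv-\zeta\,\big(g_u^{\mu\nu}\cdot(U-U^0)\big)V_{\mu\nu}+\mathsf R,\qquad\|w^{-1/2}\mathsf R\|_0\lesssim\rho .
\]
By \eqref{ap1}, $U-U^0=Dv+O_+$. Hence, uniformly in $\gamma$,
\[
\|e^{-\gamma t}w^{-1/2}\cP v\|_0\lesssim\|e^{-\gamma t}w^{1/2}Dv\|_0+\rho .
\]
Theorem \ref{lin} with small $\vartheta$ now gives
\begin{equation}\label{vlow}
\|w^{1/2}Dv\|_0+\|w^{-1/2}\cP v\|_0\lesssim\rho .
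\end{equation}

\textbf{3. The uniform error estimate.} Interpolating between \eqref{vhigh} and \eqref{vlow}, we get $\|w^{1/2}Dv\|_{n_0+3}\lesssim\rho^{1/n_1}$. Next, $P_0v=\cP v-(h^{\mu\nu}/\eps)\,\eps D_\mu D_\nu v$ and $h^{dd}=0$. So
\[
\|w^{-1/2}P_0v\|_0\lesssim\rho+\|w^{1/2}Dv\|_1\lesssim\rho^{1/n_1}.
\]
A second interpolation with \eqref{vhigh} gives $\|w^{-1/2}P_0v\|_{n_0+2}\lesssim\rho^{1/n_1^2}$. By Proposition \ref{supest},
\begin{equation}\label{vsup}
[v]\le C(K)\,\eps^\kappa,\qquad\kappa=\frac1{96Nn_1^2}.
\end{equation}

\textbf{4. Continuation.} For small $\eps$, estimate \eqref{vsup} improves the bootstrap hypothesis to $[\Psi]\le K-1$. For fixed $\eps$, the norm $[\Psi]$ is a continuous function of $T_1$ that vanishes at $T_1=0$. The bound $[\Psi]\le K$ therefore holds throughout the interval of existence, up to time $T$. By \eqref{pointwise} and \eqref{dz}, the continuation criterion is satisfied, so the solution exists up to time $T$. Finally, \eqref{uniform} follows from \eqref{vsup} and \eqref{ap5}.
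\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Take $\Phi_\eps=\eps\Psi(x,x_1/\eps)$. Part (a) follows from $[\Psi]\le C$ and Sobolev embedding.

For part (b), let $|z|\ge\eps^{1/2}$ and write
\[
(\cA-\cS)(b\,\omega)=(\cA-\cS)(b_p\,\omega)+(\cA-\cS)((b-b_p)\omega).
\]
By Lemma \ref{stat} and \eqref{bbp}, the norm $|\cdot|_{n_0}$ of this function is $O\big((\eps^{1/4}p^{-N}+p^{1/2})|z|^{-1/4}\big)$. Combining this with \eqref{uniform} proves (b).

For part (c), let $c=b\,\omega$, and define
\[
I_k(\sigma)=\int_{-\infty}^\sigma e^{i\sgn(k)(|k|^{2/3}Y\tau-\tau^3/3)}\,d\tau .
\]
This function is uniformly bounded, by \eqref{vdc}. It tends to $0$ as $\sigma\to-\infty$, and to $2\pi\Ai(-|k|^{2/3}Y)$ as $\sigma\to+\infty$. At $z=\eps^{2/3}Y$, an integration by parts gives
\[
\eps^{1/6}\widehat{\cA c}=-\pi^{-1/2}|k|^{1/6}\int I_k\big((|k|/\eps)^{1/3}s\big)\,\partial_s\hat c\,ds .
\]
We have $c(0)=Ja(0^-)\,dx_1$. By dominated convergence, $\eps^{1/6}\cA c\to B\,dx_1$ in every norm $|\cdot|_n$. By \eqref{uniform}, $\eps^{1/6}U$ has the same limit in the norm $|\cdot|_{n_0}$, hence in $C^1$. Since $\partial\Phi_\eps=\eps U$ and $\partial_1^2\Phi_\eps=(\partial_\theta+\eps\partial_1)U_1$ at $\theta=x_1/\eps$, part (c) follows.
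\end{proof}

\section{Extension to a general fold}\label{sec:fold}

Consider an equation of the form \eqref{main} near a point $x_*$, where $g(x,0)$ is now an arbitrary smooth Lorentzian inverse metric. This form is preserved by changes of coordinates. We call a timelike hypersurface $\{q=0\}$ \emph{strictly convex} if $\Hess q(X,X)>0$ for every nonzero null vector $X$ tangent to it. For a caustic we take $q>0$ on the illuminated side.

We use the classical normal form for a fold \cite{Lu}, \cite[Chapter VII]{GS}. It states that, if the projection of a Lagrangian manifold has a fold, then the two branches of its phase can be written $x_1\pm\frac23z^{3/2}$. Here $x_1$ and $z$ are smooth, and $z$ is a defining function of the caustic.

\begin{prop}\label{wavetrain}
Suppose that a Lagrangian manifold of nonzero null covectors has a fold over $x_*$, and that its caustic is timelike and strictly convex. Then Assumptions \ref{A1}--\ref{A3} hold after a change of coordinates, a division by $g^{dd}$, and a modification of the coefficients outside a neighborhood of $x_*$. Up to sign, the branches of the phase are $\phi_\pm$.
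\end{prop}

\begin{proof}
For $z\ge0$, the eikonal equations for the two branches are equivalent to
\[
g(dx_1,dx_1)+z\,g(dz,dz)=0,\qquad g(dx_1,dz)=0 .
\]
On the caustic, complete $x_1$ to a coordinate system $x'$ in which $dx_0$ is timelike. Extend $x'$ to be constant along the gradient of $z$. For $z\ge0$ this leaves $x_1$ unchanged. After division by $g^{dd}(x,u)$, we obtain the form required by Assumption \ref{A1}, with $r^{11}=z$ for $z\ge0$. Hence $r^{11}\le z/2$ for small $z\le0$. At $z=0$ the covector $dx_1$ is null and $dx_0$ is timelike, so $r^{01}\ne0$. We make $r^{01}$ negative by changing the sign of $x_1$ if necessary.

Strict convexity says that $\partial_zr$ is positive on the nonzero null covectors of $r$. Finsler's lemma states that a quadratic form which is positive on the nonzero zeros of another form becomes positive definite after adding a suitable multiple of that form. This gives $c_1$ at $x_*$, and by continuity near $x_*$.

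Finally, compose the coefficients with a smooth map $(x',z)\mapsto(\chi_1(x'),\chi_2(z))$. We choose it to be the identity near $x_*$, to have bounded derivatives, and to take values in a small neighborhood of $x_*$. The assumptions then hold globally for small $z_0$.
\end{proof}

By finite propagation speed, the modification does not affect solutions launched near $x_*$ for a short time. The proposition applies, for instance, to time-harmonic sound waves in a uniform gas at rest whose caustic is a strictly convex surface. When $d=2$, every fold of such a wave is of this type.

For pulses no convexity hypothesis is needed. A pulse is attached to a single front, and we are free to choose the neighboring level sets of its phase. A front meets a fold caustic along a cuspidal edge. This is a submanifold $\cC$ of codimension two on which the metric is degenerate, and whose null direction $L$ satisfies $\nabla_LL\notin T\cC$. The front is the union of the null geodesics tangent to $L$. In the normal form, $\cC=\{x_1=z=0\}$, and the condition on $\nabla_LL$ expresses that $\partial_zr^{11}\ne0$.

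\begin{prop}\label{pulse}
Near any point $x_*$ of a cuspidal edge, the front is the zero set of a two-valued phase to which Proposition \ref{wavetrain} applies.
\end{prop}

\begin{proof}
\textbf{1.} Choose defining functions $q_1,q_2$ of $\cC$ such that $dq_1$ is the covector dual to $L$ along $\cC$. Then $dq_2$ is spacelike, since it annihilates $L$ and is independent of $dq_1$. We have $dq_1(\nabla_LL)=0$, and therefore
\[
\Hess q_2(L,L)=-dq_2(\nabla_LL)\ne0 .
\]
Choose the sign of $q_2$ so that this quantity is positive. Let $\tau$ be a time function vanishing at $x_*$, and set $q=q_2+\Lambda\tau q_1$ for a constant $\Lambda$. At $x_*$ we have $dq=dq_2$ and
\[
\Hess q(X,X)=\Hess q_2(X,X)+2\Lambda\,d\tau(X)\,dq_1(X).
\]
On nonzero null vectors, the product $d\tau(X)\,dq_1(X)$ has a fixed sign, and it vanishes only when $X$ is parallel to $L$. By compactness, $\Hess q$ is positive on all nonzero null vectors if $|\Lambda|$ is large and $\Lambda$ has the appropriate sign. Thus, near $x_*$, the set $\{q=0\}$ is a strictly convex timelike hypersurface containing $\cC$.

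\textbf{2.} Inside this hypersurface, $\cC$ is a null hypersurface. It is therefore locally the zero set of a solution $\phi_0$, with $d\phi_0\ne0$, of the eikonal equation for the induced metric. The null geodesics of spacetime that are tangent to the gradient of $\phi_0$ form a Lagrangian manifold. Along each of them $q$ has a nondegenerate minimum equal to zero, so the projection has a fold with caustic $\{q=0\}$. The phase is constant along these geodesics and equals $\phi_0$ on the caustic. Its zero set is therefore the given front.
\end{proof}

Any other defining function of the incident sheet has the form $q(x)\phi_-$, with $q$ smooth and nonvanishing. A pulse source written with that function is a source of the type in \eqref{main}, with profile $f(x,q(x)\theta)$. Theorem \ref{thm} therefore applies to pulses near every fold point.

\appendix
\section{Commutator and multiplier estimates}\label{app}

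We use two classical results. The first is the commutator theorem of Coifman and Meyer \cite{CM}. If $S$ is a Fourier multiplier with symbol in $S^0_{1,0}$ and $q$ is Lipschitz, then $[q,S]\partial_j$ and $\partial_j[q,S]$ are bounded on $L^2$. Their norms are at most $C\|\nabla q\|_\infty$, where $C$ depends on finitely many seminorms of the symbol. Applying this to $\sum_\lambda\pm S_\lambda$ and averaging over the signs gives
\begin{equation}\label{CM}
\sum_\lambda\big(|[q,S_\lambda]\partial_ju|_0^2+|\partial_j[q,S_\lambda]u|_0^2\big)\lesssim\|\nabla q\|_\infty^2\,|u|_0^2 .
\end{equation}

The second is the weighted multiplier theorem \cite{KW}. A multiplier on $\R$ whose symbol satisfies the Mikhlin conditions $|\xi^l\partial_\xi^l\sigma(\xi)|\le C_l$ is bounded on $L^2(w\,dz)$ for every $A_2$ weight $w$. The bound depends only on finitely many $C_l$ and on the $A_2$ constant. Our weights $w$ belong to $A_2$ uniformly in $\eps$. Adding the unweighted estimate gives a bound on $L^2((\gamma+w)\,dz)$ that is uniform in $\gamma$ and $\eps$.

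The last estimate is of Calder\'on type. In the proof of Proposition \ref{nonconc} it is applied at each fixed $x'$.

\begin{lem}\label{comm}
Let $A$ be the multiplier on $\R$ with symbol $i\xi\langle\xi\rangle^{-4/5}$, and let $q$ be bounded and Lipschitz. Then
\[
|([q,A]u,v)|\le C\,\|q'\|_\infty\,\|u\|_{H^{-2/5}}\,\|v\|_{H^{-2/5}} .
\]
\end{lem}

\begin{proof}
Let $u_j$ and $v_l$ be the inhomogeneous dyadic pieces of $u$ and $v$, and let $n=\max(j,l)$.

If $|j-l|\le2$, then in $([q,A]u_j,v_l)$ we may localize the symbol of $A$ to $\langle\xi\rangle\sim2^n$. The resulting kernel $\mathsf k$ satisfies $\int|z\,\mathsf k(z)|\,dz\lesssim2^{-4n/5}$.

If $|j-l|>2$, we may replace $q$ by its part at frequencies $\sim2^n$, which is $O(2^{-n}\|q'\|_\infty)$. At the frequencies involved, the symbol of $A$ is $O(2^{n/5})$.

In both cases,
\[
|([q,A]u_j,v_l)|\lesssim2^{-4n/5}\,\|q'\|_\infty\,\|u_j\|_{L^2}\,\|v_l\|_{L^2}.
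\]
Since $2^{-4n/5}=2^{-2j/5}\,2^{-2l/5}\,2^{-2|j-l|/5}$, Schur's test completes the proof.
\end{proof}

\end{document}
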